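\documentclass{article}
\usepackage[british]{babel}
\usepackage[letterpaper,top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\CF}{\mathcal{F}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fp}{\mathfrak{p}}
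\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\AAA}{\mathbf{A}}
\newcommand{\Ql}{\overline{\mathbf{Q}}_\ell}
\newcommand{\Fl}{\overline{\mathbf{F}}_\ell}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\BX}{\boxtimes}
\newcommand{\git}{\mathbin{/\mkern-6mu/}}

\title{Character Sheaves and Nilpotent Singular Support\\ in Every Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a connected reductive group over an algebraically closed field of any characteristic $p>0$. We show that an irreducible $G$-equivariant perverse sheaf on the Lie algebra of $G$, or on $G$ itself, is a character sheaf exactly when its singular support is nilpotent and its ramification at infinity is suitably bounded along certain curves through a general point of its support. For Lie algebras, this removes the restriction on $p$ from a theorem of Zhou and weakens its quasi-admissibility hypothesis. For groups, it is the analogue of the theorem of Mirković--Vilonen and Ginzburg. We also describe all irreducible equivariant perverse sheaves with nilpotent singular support, and extend Lusztig's results on cuspidal and admissible sheaves on Lie algebras to all $p$.
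\end{abstract}

\section{Introduction}
Character sheaves on a reductive Lie algebra were introduced by Lusztig \cite{Lus87}, in large positive characteristic, as a counterpart of his theory for reductive groups \cite{Lus84,Lus85}. Over the complex numbers, Mirković \cite{Mir04} described them in terms of singular support. Zhou carried this description over to positive characteristic:

\begin{theorem}[{\cite[1.2]{Zho24b}}]\label{thm_zhou}
Let $G$ be a connected reductive group with Lie algebra $\g$, over an algebraically closed field whose characteristic $p>0$ is large enough for the root system of $G$. The character sheaves on $\g$ are the irreducible $G$-equivariant perverse sheaves that are quasi-admissible and have nilpotent singular support.
\end{theorem}

The hypothesis on $p$ excludes $2$, the bad primes, and the primes dividing the index of connection of a Levi subgroup. For $\mathbf{GL}_n$ it requires $p>n$. Quasi-admissibility prescribes the sheaf on every Lusztig stratum: it must be lisse there, and of Artin--Schreier type in the central directions. A version with modular coefficients is given in \cite{San24}.

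On the group $G$, in characteristic zero, nilpotent singular support alone characterises character sheaves \cite{MV88,Gin89}. In positive characteristic, Psaromiligkos \cite{Psa25} proved that character sheaves on $G$ have nilpotent singular support. As far as we know, no converse was available.

We remove the hypothesis on $p$, and replace quasi-admissibility by a growth condition. For $x\in\g$ with semisimple part $x_s$, let $C_x\subseteq\g$ be the space of vectors fixed by $Z_G(x_s)^\circ$. Call $\CF$ \emph{moderate} if, for general $x$ in its support and all $c\in C_x$, its restriction to the line $x+tc$ has slopes $\leq1$ at $t=\infty$. When $p=2$, we also ask for slopes $\leq2$ along the parabolas $x+tc+t^2c'$, with $c,c'\in C_x$. Our main result is:

\begin{theorem}[Theorem \ref{thm_main}]\label{thm_intro_lie}
Let $G$ be a connected reductive group over an algebraically closed field of arbitrary characteristic $p>0$, and let $\CF$ be an irreducible $G$-equivariant perverse $\Ql$-sheaf on $\g$. The following are equivalent:\\
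1) $\CF$ is a character sheaf;\\
2) $\CF$ is admissible;\\
3) $\CF$ has nilpotent singular support and is quasi-admissible;\\
4) $\CF$ has nilpotent singular support and is moderate.
\end{theorem}

The other terms are defined in §\ref{sec_classes}. For $p$ as in Theorem \ref{thm_zhou} they have their usual meaning, and even then the implication from 4) to 1) is new. The method also applies to the group. There $C_x$ is the largest central torus of $Z_G(x_s)^\circ$, and $\CF$ is called moderate if, for general $x$ in its support, it is tame and quasi-unipotent at infinity along the translates by $x$ of the one-parameter subgroups of $C_x$.

\begin{theorem}[Theorem \ref{thm_main}, Corollary \ref{cor_tame}]\label{thm_intro_group}
For every $p>0$, the equivalences of Theorem \ref{thm_intro_lie} hold for irreducible conjugation-equivariant perverse sheaves on $G$. In particular, the middle extension of an irreducible equivariant tame local system with finite monodromy is a character sheaf if and only if its singular support is nilpotent.
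\end{theorem}

The growth condition cannot be dropped for any $G\neq1$ (Remark \ref{rmk_sharp}). The next theorem says what happens without it.

\begin{theorem}[Theorem \ref{thm_classify}]\label{thm_intro_class}
For every $p>0$, an irreducible equivariant perverse sheaf on $\g$ (resp.\ $G$) has nilpotent singular support if and only if it is an irreducible constituent of $\Ind^G_P(\delta^*\CE\otimes\CK_0)$ for some parabolic $P$, with Levi factor $L$, some cuspidal sheaf $\CK_0$ on $\fl$ (resp.\ $L$), and some local system $\CE$ on $\mathrm{Lie}(L/[L,L])$ (resp.\ $L/[L,L]$). Here $\delta$ is the quotient map.
\end{theorem}

Let us describe the proof and how it differs from \cite{Mir04,Zho24b}. Those papers obtain a cuspidal sheaf by restricting $\CF$ to the regular part of a Levi subalgebra. In small characteristic this regular part can be empty, as it is for $\mathfrak{sl}_2$ when $p=2$. We use parabolic restriction instead. It is a hyperbolic localisation, and we deduce from Richarz's theorem on nearby cycles \cite{Ric19} that it preserves nilpotent singular support. Thus $\CF$ is a quotient of the induction of a sheaf $\CK$ which has nilpotent singular support and is killed by all proper parabolic restrictions. We show that $\CK$ is lisse in the central directions. The resulting local system can be read off at a general point of the support of $\CF$, and a Liouville-type lemma shows that it is an Artin--Schreier or Kummer sheaf if $\CF$ is moderate.

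For this to work on $\g$, we need to understand cuspidal sheaves in small characteristic. Here $\g$ and $\g^*$ need not be isomorphic, centralisers need not be Levi subgroups, and the Jordan decomposition on $\g^*$ is delicate (see \cite{ST26}). The following theorem is proved by playing $\g$ and $\g^*$ against each other. It uses neither a classification of cuspidal sheaves nor the Jordan decomposition on $\g^*$.

\begin{theorem}[Theorem \ref{thm_cusp}, Corollary \ref{cor_cusp}]\label{thm_intro_cusp}
Let $G$ be semisimple and $p>0$ arbitrary. If $\g$ carries a cuspidal sheaf, then $p$ does not divide the index of connection of $G$. An irreducible equivariant perverse sheaf on $\g$ is cuspidal if and only if it and its Fourier transform are supported on the nilpotent cones, if and only if it is supported on the nilpotent cone and has nilpotent singular support.
\end{theorem}

For large $p$, the first of these equivalences, and the equivalence of 1) and 2) in Theorem \ref{thm_intro_lie}, are due to Lusztig \cite{Lus87} (see also \cite{Let05}). The second equivalence is due to Zhou for large $p$, and we use his theorem on the Fourier transform \cite{Zho24a} as he does. On the group, the equivalence of 1) and 2) is Lusztig's theorem \cite{Lus85,Lus12}, which we quote.

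§\ref{sec_strata} collects the geometry of orbits that we need, and §\ref{sec_prelim} treats parabolic induction and restriction. Cuspidal sheaves are studied in §\ref{sec_cusp}. Theorem \ref{thm_intro_class} is proved in §\ref{sec_nilp}, and Theorems \ref{thm_intro_lie} and \ref{thm_intro_group} in §\ref{sec_main}.

\subsection*{Conventions}
The base field $k$ is algebraically closed of characteristic $p>0$, and $\ell\neq p$ is a prime. A sheaf is an object of $D(Y)=D^b_c(Y,\Ql)$, and functors are derived. A local system is a lisse sheaf in degree $0$. The irreducible constituents of a sheaf are the simple subquotients of its perverse cohomology sheaves. Supports are closed, and Tate twists are ignored. We write $D_H$, $Perv_H$ and $IrrPerv_H$ for equivariant sheaves, equivariant perverse sheaves, and the irreducible ones among the latter. We fix a non-trivial character $\psi$ of $\mathbf{Z}/p$. It defines Artin--Schreier sheaves $\CL_\psi(f)$ and the Fourier transform $\CF\mapsto\widehat\CF$ \cite{Lau87}.

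$G$ is a connected reductive group with maximal torus $T$ and root system $\Phi$. The index of the root lattice in the weight lattice is denoted by $e(G)$. Unless we say otherwise, a parabolic $P=L\ltimes U$ has $T\subseteq L$, and $P^-=L\ltimes U^-$ is its opposite. We write $L'$ for the derived group of $L$, and $Z_L$ for its largest central torus. Lie algebras are denoted by Gothic letters.

We treat two cases at once. For a subgroup or quotient group $H$, put $X_H=H$ in the \underline{group case} and $X_H=\fh$ in the \underline{Lie algebra case}. Put $X=X_G$. In statements covering both cases, the operation on $X_H$ is written multiplicatively, and ``nilpotent'' means unipotent in the group case. The adjoint action is written ${}^gx$, the Jordan decomposition is $x=x_sx_n$, and $\CN_H\subseteq X_H$ is the set of nilpotent elements. We have the natural maps
\[
X\xleftarrow{\ i\ }X_P\xrightarrow{\ \pi\ }X_L,\qquad \nu:X_{Z_L}\times X_{L'}\to X_L,\qquad \delta:X_L\to X_{L/L'},\qquad \chi:X\to X\git G .
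\]

We regard $\fl^*$ as the annihilator of $\fu\oplus\fu^-$ in $\g^*$. Let $\CN_G^*\subseteq\g^*$ be the set of linear forms that vanish on the Lie algebra of some Borel subgroup. By the Hilbert--Mumford criterion, it is the zero locus of the homogeneous invariant polynomials of positive degree. We identify $T^*X$ with $X\times\g^*$ by left translation, and say that $\CF$ has \underline{nilpotent singular support} if $SS(\CF)\subseteq X\times\CN_G^*$.

For singular supports we use \cite{Bei16} and \cite[1.5]{Bar23}. In particular, $SS(\CF)$ is the union of the singular supports of the irreducible constituents of $\CF$, and it obeys the usual rules for smooth pullback and proper pushforward. A map to a smooth variety is universally locally acyclic (ULA) relative to $\CF$ if no non-zero covector of the target pulls back into $SS(\CF)$. To bound $SS(\CF)$, it suffices to test functions on open subsets.

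\section{Strata and orbits in arbitrary characteristic}\label{sec_strata}
We recall some facts valid for all $p$ (see \cite{Bor91,Jan04}). Every semisimple element of $X_H$, for $H$ connected, lies in $X_{T'}$ for a maximal torus $T'$ of $H$. For $s\in X_T$, let $\Phi_s$ be the set of roots with $\alpha(s)=1$ in the group case, and with $d\alpha(s)=0$ in the Lie algebra case. Then $H=Z_G(s)^\circ$ is reductive with root system $\Phi_s$, and the elements with semisimple part $s$ form the set $s\CN_H$. A reductive group $H$ has finitely many orbits on $\CN_H$ \cite{Lus76,HS85}. Finally, $\chi(x)=\chi(y)$ if and only if $x_s$ and $y_s$ are conjugate.

It follows that $\chi$ has finite fibres on $X_T$, and hence on $X_{Z_L}y$ for any $y\in X_L$. It also follows that each fibre of $\chi|_{X_L}$ is a finite union of $L$-orbits. Moreover $\chi$ is constant on the fibres of $\pi$, since a cocharacter defining $P$ contracts them.

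\begin{definition}
For $x\in X$, put $H_x=Z_G(x_s)^\circ$. Let $C_x$ be the largest central torus of $H_x$ in the group case, and the space of $H_x$-fixed vectors in $\g$ in the Lie algebra case. Put
\[A_x=\{xc\mid c\in C_x,\ H_{xc}=H_x\}.\]
\end{definition}

The element $xc$ has semisimple part $x_sc$ and nilpotent part $x_n$. The set $A_x$ is an open neighbourhood of $x$ in $xC_x$, and $A_y=A_x$ for $y\in A_x$. By the facts above, there are finitely many sets $A_x$ up to conjugacy. Their saturations ${}^GA_x$ play the role of the Lusztig strata. In the Lie algebra case with $p$ as in Theorem \ref{thm_zhou}, $H_x$ is a Levi subgroup $L$, and $A_x=Z_r(\fl)+x_n$ in the notation of \cite{Zho24b}.

The next two lemmas are well known for groups (see \cite[§§1--2]{Lus84}). We give the proofs because we need them for Lie algebras with no restriction on $p$.

\begin{lemma}\label{lem_descent}
Let $s\in X_T$, $H=Z_G(s)^\circ$ and $y\in\CN_{H\cap L}$. The action map
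$U\times^{U\cap H}(syX_{U\cap H})\to syX_U$ is an isomorphism.
\end{lemma}

\begin{proof}
If $x\in syX_U$, then $x_s\in sX_U$. A semisimple element of $X_{TU}$ is $U$-conjugate to its projection to $X_T$, so $x_s$ is $U$-conjugate to $s$. The elements of $syX_U$ with semisimple part $s$ form the set $syX_{U\cap H}$, and the centraliser of $s$ in $U$ is $U\cap H$. So the map is bijective. For $x\in syX_{U\cap H}$, the operator $\mathrm{ad}(x)$, resp.\ $\mathrm{Ad}(x)-1$, is invertible on $\fu/(\fu\cap\fh)$, because $x_s=s$. So the map is also étale.
\end{proof}

\begin{lemma}\label{lem_dim}
Let $\CO\subseteq X$ be a $G$-orbit, $\CO'\subseteq X_L$ an $L$-orbit, and $y\in\CO'$. If $\CO\cap\pi^{-1}(y)$ is non-empty, its dimension $f$ satisfies $2f\leq\dim\CO-\dim\CO'$.
\end{lemma}

\begin{proof}
We follow \cite[1.2]{Lus84} and use induction on $\dim G$. We may assume $P\neq G$. Let $Y=G\times^P\pi^{-1}(\CO')$. We claim that $\dim(Y\times_XY)\leq2\dim U+\dim\CO'$.

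Each $G$-orbit on $G/P\times G/P$ contains a pair $(P_1,P_2)$ of conjugates of $P$ containing $T$, and has dimension $2\dim U-\dim(U_1\cap U_2)$. Put $M=L_1\cap L_2$. An element of $X_{P_1\cap P_2}$ is uniquely a product $mu_1u_2u$ with
\[m\in X_M,\quad u_1\in X_{L_1\cap U_2},\quad u_2\in X_{U_1\cap L_2},\quad u\in X_{U_1\cap U_2}.\]
It gives a point of $Y\times_XY$ when, for $j=1,2$, the element $mu_j$ lies in the orbit of $L_j$ corresponding to $\CO'$. This confines $m$ to finitely many $M$-orbits $\CO''$. For fixed $m\in\CO''$, the induction hypothesis for $L_j$ shows that $u_j$ varies in a set of dimension at most $\frac12(\dim\CO'-\dim\CO'')$. So the fibre of $Y\times_XY$ over $(P_1,P_2)$ has dimension at most $\dim\CO'+\dim(U_1\cap U_2)$. The claim follows.

The fibres of $Y\to X$ over $\CO$ have dimension $e=\dim U+\dim\CO'+f-\dim\CO$. The claim gives $\dim\CO+2e\leq2\dim U+\dim\CO'$, which is the required inequality.
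\end{proof}

\section{Definitions and preliminary results}\label{sec_prelim}
\subsection{Parabolic induction and restriction}
\begin{definition}
\underline{Parabolic restriction} is the functor $\Res^G_P=\pi_!i^*:D_G(X)\to D_L(X_L)$. \underline{Parabolic induction} is the functor $\Ind^G_P\CK=a_*\widetilde\CK[2\dim U]$. Here $a:G\times^PX_P\to X$ is the action map, which is proper, and $\widetilde\CK$ is the descent of the pullback of $\CK$ to $G\times X_P$.
\end{definition}

Restriction is transitive. In the Lie algebra case, the diagram $\g^*\hookleftarrow\fu^\perp\to\fl^*$ defines similar functors for sheaves on $\g^*$ and $\fl^*$. The Fourier transform intertwines the two pairs of functors, by its compatibility with linear maps. The fibres of $\fu^\perp\to\fl^*$ are the sets $\eta+\fp^\perp$, and invariant polynomials are constant on them.

\begin{lemma}\label{lem_exact}
1) $\Ind^G_P$ has left adjoint $\Res^G_P$ and right adjoint $\Res^G_{P^-}$.\\
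2) These functors are perverse t-exact.
\end{lemma}

For groups this is proved in \cite{BYD21}. The following argument covers both cases for all $p$.

\begin{proof}
1) Since $\pi$ is smooth and $a$ is proper, the left and right adjoints are $\pi_!i^*$ and $\pi_*i^!$. Let $\Gm$ act on $X$ through a cocharacter defining $P$. The fixed locus is $X_L$, the attractor is $X_P$, and the repeller is $X_{P^-}$. Braden's theorem \cite{Bra03,DG14} gives $\pi_*i^!\cong\Res^G_{P^-}$.

2) It suffices to prove that $\pi_!i^*$ is right t-exact. Indeed, its Verdier dual $\pi_*i^!$ is then left t-exact, and 1) gives the rest. By dévissage, it suffices to treat $\CM[\dim S]$, where $\CM$ lies in degree $0$ and is extended by zero from a $G$-stable locally closed subset $S$ whose orbits all have the same dimension $d$. Then $\dim\chi(S)=\dim S-d$.

Suppose $H^j_c(S\cap\pi^{-1}(y),\CM)\neq0$. Then $\chi(y)\in\chi(S)$. Also $\pi^{-1}(y)$ meets only finitely many orbits, so Lemma \ref{lem_dim} gives $\dim({}^Ly)\leq d-j$. Each fibre of $\chi|_{X_L}$ is a finite union of $L$-orbits, so such $y$ form a set of dimension at most $\dim\chi(S)+d-j=\dim S-j$. This is the support condition we need.
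\end{proof}

\begin{lemma}\label{lem_nilp_levi}
$\CN_G^*\cap\fl^*\subseteq\CN_L^*$. In particular, $\CN_G^*\cap\ft^*=\{0\}$.
\end{lemma}

\begin{proof}
Let $\xi\in\CN^*_G\cap\fl^*$. The Borel subgroups whose Lie algebra is killed by $\xi$ form a non-empty complete variety, on which $Z_L$ acts. If $B$ is a fixed point, then $B\cap L$ is a Borel subgroup of $L$.
\end{proof}

\begin{proposition}\label{prop_SS}
1) For $\CF\in Perv_G(X)$, we have $SS(\Res^G_P\CF)\subseteq SS(\CF)\cap(X_L\times\fl^*)$.\\
2) $\Res^G_P$ and $\Ind^G_P$ preserve the class of perverse sheaves with nilpotent singular support.
\end{proposition}

\begin{proof}
1) Choose an equivariant, perverse, torsion-free integral model $\CF_0$ of $\CF$, and let $\CM$ be its reduction modulo $\ell$. By \cite[1.5 (ii)--(v)]{Bar23}, we have $SS(\CM)=SS(\CF)$ and $SS(\Res^G_P\CF)\subseteq SS(\Res^G_P\CM)$. So it suffices to treat the torsion sheaf $\CM$.

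Let $\Gm$ act as in the proof of Lemma \ref{lem_exact}. The subset $X_{U^-}X_LX_U$ is open in $X$, and its projection $\rho$ to $X_L$ is $\Gm$-invariant. Let $f$ be a function on an open subset $V\subseteq X_L$ whose differential avoids $SS(\CM)\cap(X_L\times\fl^*)$. We must show that $f$ is locally acyclic relative to $\Res^G_P\CM$. Put
\[\Omega=\{x\in\rho^{-1}(V)\mid d(f\rho)_x\notin SS(\CM)\}.\]
This is a $\Gm$-stable open set, on which $f\rho$ is ULA relative to $\CM$. At $y\in V$, the covector $d(f\rho)_y$ is $df_y\in\fl^*\subseteq\g^*$. Hence $\Omega$ contains $V$, and therefore contains $\pi^{-1}(V)$. So $(\Res^G_P\CM)|_V$ is the hyperbolic localisation of $\CM|_\Omega$.

By \cite[Theorem B and its Corollary]{Ric19}, hyperbolic localisation of $\Gm$-equivariant torsion sheaves commutes with nearby cycles along an invariant function. The comparison map is built from base change maps, so it is compatible with the specialisation maps from the special fibre. Since $\CM|_\Omega$ has no vanishing cycles along $f\rho$, the sheaf $\Res^G_P\CM$ has none along $f$.

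2) For restriction, combine 1) with Lemma \ref{lem_nilp_levi}. For induction, let $\CK$ have nilpotent singular support. If $(x,\xi)\in SS(i_*\pi^*\CK)$, then $\xi|_\fp$ is the pullback of an element of $\CN_L^*$, so $\xi\in\CN_G^*$. View $\widetilde\CK$ as a sheaf on $G/P\times X$. Its pullback to $G\times X$ is the pullback of $i_*\pi^*\CK$ by the smooth map $(g,x)\mapsto{}^{g^{-1}}x$. Hence the $X$-component of each covector in $SS(\widetilde\CK)$ is nilpotent. Now push forward along the proper map $G/P\times X\to X$.
\end{proof}

\subsection{Classes of sheaves}\label{sec_classes}
A \underline{character local system} on a vector space is a sheaf $\CL_\psi(\xi)$ with $\xi$ linear. On a torus, it is a rank one local system trivialised by $z\mapsto z^n$ for some $n$ prime to $p$. These local systems are invariant under translation, so the notion also makes sense on a coset such as $xC_x$.

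\begin{definition}[cuspidal and admissible sheaves]
A sheaf $\CK\in D_G(X)$ is \underline{precuspidal} if $\Res^G_P\CK=0$ for all $P\neq G$. It is \underline{cuspidal} if it is moreover perverse and irreducible, and its pullback by the translation map $X_{Z_G}\times X\to X$ is $\CL\BX\CK$ for a character local system $\CL$. An \underline{admissible} sheaf is an irreducible constituent of $\Ind^G_P\CK$ for some $P$ and some cuspidal $\CK$ on $X_L$.
\end{definition}

By Lemma \ref{lem_exact}, the irreducible constituents of a precuspidal sheaf are precuspidal.

\begin{definition}[orbital and character sheaves]
An irreducible equivariant perverse sheaf on $\g$ or $\g^*$ is \underline{orbital} if its support is the closure of one orbit. We call $\CF\in IrrPerv_G(\g)$ a \underline{character sheaf} if $\widehat\CF$ is orbital on $\g^*$. Character sheaves on $G$ are those of \cite[2.10]{Lus85}.
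\end{definition}

\begin{definition}[quasi-admissible sheaves]
$\CF\in IrrPerv_G(X)$ is \underline{quasi-admissible} if, for all $x\in X$ and all $j$, the sheaf $\CH^j(\CF)|_{A_x}$ is a local system whose simple subquotients are restrictions of character local systems on $xC_x$.
\end{definition}

In the Lie algebra case with $p$ as in Theorem \ref{thm_zhou}, equivariance shows that this agrees with the definition in \cite{Zho24b}.

\begin{definition}[moderate sheaves]\label{def_mod}
Let $C$ be a vector space or a torus, and consider a sheaf on a coset of $C$. We say that the sheaf is \underline{moderate at} a point $x$ if its cohomology sheaves satisfy the following condition at $t=\infty$.\\
1) If $C$ is a vector space: their pullbacks by $t\mapsto x+tc$ have slopes $\leq1$, for all $c\in C$. If $p=2$, we also require that their pullbacks by $t\mapsto x+tc+t^2c'$ have slopes $\leq2$, for all $c,c'\in C$.\\
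2) If $C$ is a torus: their pullbacks by $t\mapsto x\lambda(t)$ have tame and quasi-unipotent monodromy, for all cocharacters $\lambda$ of $C$.\\
We call $\CF\in IrrPerv_G(X)$ \underline{moderate} if $\CF|_{xC_x}$ is moderate at $x$ for all $x$ in a dense open subset of $\supp(\CF)$.
\end{definition}

Quasi-unipotence appears because Lusztig's Kummer local systems have finite order. Quasi-admissible sheaves are moderate, since each curve above lies in $A_x$ for all but finitely many $t$. The converse is false. For example, every orbital sheaf on $\g$ is moderate, but it is not quasi-admissible if the orbit is not nilpotent.

\begin{lemma}\label{lem_datum}
For every $\CF\in IrrPerv_G(X)$ there exist a parabolic $P$ and a precuspidal $\CK\in IrrPerv_L(X_L)$ such that $\CK$ is a subobject of $\Res^G_{P^-}\CF$ and $\CF$ is a quotient of $\Ind^G_P\CK$. For such a pair, $\chi(\supp(\CK))$ lies in the closure of $\chi(\supp(\CF))$.
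\end{lemma}

We call $(P,\CK)$ a \underline{datum} for $\CF$.

\begin{proof}
Choose $P^-$ minimal with $\Res^G_{P^-}\CF\neq0$. This restriction is perverse, and it is precuspidal by transitivity. Let $\CK$ be a simple subobject. Adjunction gives a non-zero map $\Ind^G_P\CK\to\CF$. The last assertion holds because $\chi$ is constant on the fibres of $X_{P^-}\to X_L$.
\end{proof}

\section{Cuspidal sheaves, admissible sheaves and character sheaves}\label{sec_cusp}
The aim of this section is to describe precuspidal sheaves for all $p$, and to deduce that the admissible sheaves are the character sheaves.

\begin{lemma}\label{lem_isolated}
Let $\CK\in D_G(X)$ be precuspidal, $s\in X_T$ and $H=Z_G(s)^\circ$. Let $\CK^s\in D_H(X_H)$ be the pullback of $\CK$ by $\CN_H\to X$, $y\mapsto sy$, extended by zero. Then $\CK^s$ is precuspidal for $H$. It vanishes unless $\Phi_s$ and $\Phi$ have the same rank.
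\end{lemma}

\begin{proof}
Let $\lambda$ be a cocharacter of $T$ that is not central in $G$, let $P$ be the parabolic it defines, and let $y\in\CN_{H\cap L}$. By Lemma \ref{lem_descent} and equivariance,
\[0=R\Gamma_c(syX_U,\CK)\cong R\Gamma_c(syX_{U\cap H},\CK)[-2\dim(U/U\cap H)].\]
Up to shift, the right side is the stalk at $y$ of $\Res^H_{P\cap H}\CK^s$. The stalks at non-nilpotent points vanish as well, so $\Res^H_{P\cap H}\CK^s=0$. Every proper parabolic of $H$ containing $T$ arises as such a $P\cap H$. If $\Phi_s$ has smaller rank than $\Phi$, we can choose $\lambda$ orthogonal to $\Phi_s$. Then $P\cap H=H$, so $\CK^s=0$.
\end{proof}

We will use the following observation twice. Let $Y$ be a variety with trivial $G$-action, and let $Y'$ be a $G$-variety with finitely many orbits.
\begin{quote}
$(\ast)$ Every object of $IrrPerv_G(Y\times Y')$ is an external product of irreducible perverse sheaves.
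\end{quote}
Indeed, such an object is the middle extension of an equivariant local system on some $Y_0\times\CO$, with $Y_0$ smooth and connected and $\CO$ an orbit. This local system is an irreducible representation of the product of $\pi_1(Y_0)$ with the finite component group of a stabiliser, and is therefore a tensor product.

\begin{theorem}\label{thm_cusp}
Suppose that $\g$ carries a non-zero precuspidal sheaf. Then:\\
1) $p\nmid e(G)$, and $\g=\fz\oplus\g'$, where $\fz=\mathrm{Lie}(Z_G)$ and $\g'=\mathrm{Lie}(G')$.\\
2) Every precuspidal $\CK\in IrrPerv_G(\g)$ has the form $\CE\BX\CC$, where $\CE$ is an irreducible perverse sheaf on $\fz$ and $\CC\in IrrPerv_{G'}(\g')$ is precuspidal.\\
3) Every precuspidal sheaf $\CC$ on $\g'$ is supported on $\CN_{G'}$, has Fourier transform supported on $\CN^*_{G'}$, and has nilpotent singular support. In particular, only finitely many of them are perverse and irreducible.
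\end{theorem}

\begin{proof}
We use induction on the number of roots. Let $\CK\neq0$ be precuspidal.

\medskip
\underline{Step 1}: \emph{if $s\in\ft$ and $\CK^s\neq0$, then $\Phi_s=\Phi$.} Suppose not, and let $H=Z_G(s)^\circ$. By Lemma \ref{lem_isolated}, $\Phi_s$ has the same rank as $\Phi$, and $\fh$ carries a non-zero precuspidal sheaf. By induction, $p\nmid e(H)$. The lattice $\mathbf{Z}\Phi$ lies between the root lattice and the weight lattice of $\Phi_s$. So $\mathbf{Z}\Phi/\mathbf{Z}\Phi_s$ is finite of order prime to $p$. The homomorphism $\mathbf{Z}\Phi\to k$, $\alpha\mapsto d\alpha(s)$, factors through this group, hence vanishes. This contradicts $\Phi_s\neq\Phi$.

\medskip
\underline{Step 2}: \emph{the theorem holds if $G$ is semisimple and $p\nmid[X^*(T):\mathbf{Z}\Phi]$.} In this case the forms $d\alpha$ span $\ft^*$. By Step 1, every precuspidal sheaf is supported on $\CN_G$.

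Every equivariant sheaf supported on $\CN_G$ is monodromic, which means that its cohomology sheaves are tame local systems on each punctured line $k^\times x$. To see this, we argue as in \cite[§4]{Zho24b}. There are finitely many nilpotent orbits, so each is stable under scaling. For nilpotent $x\neq0$, the stabiliser of $kx$ in $G$ therefore acts transitively on $k^\times x$. So it has a cocharacter $\theta$ with ${}^{\theta(t)}x=t^mx$ and $m\neq0$. Hence the cohomology sheaves on $k^\times x$ become constant after pullback by $t\mapsto t^m$, and so are tame.

By \cite[2.5, 1.2]{Zho24a}, the Fourier transform of a monodromic sheaf is monodromic, and the two have the same singular support in $\g\times\g^*$. In particular, every precuspidal sheaf on $\g^*$ is monodromic, so its support is a cone.

Suppose that $\widehat\CK$ has a non-zero stalk at some $\xi\notin\CN_G^*$. Choose a homogeneous invariant polynomial $f$ of positive degree with $f(\xi)\neq0$. Restrict $\widehat\CK$ to the hypersurface $\{f=f(\xi)\}$ and extend by zero. The result is non-zero. It is precuspidal, because $f$ is constant on each $\eta+\fp^\perp$. But the hypersurface contains no non-empty cone, which is a contradiction. So $\widehat\CK$ is supported on $\CN_G^*$, and therefore $SS(\CK)\subseteq\g\times\CN^*_G$. This proves 3).

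It remains to show that $p\nmid e(G)$. We have $e(G)=[X^*(T):\mathbf{Z}\Phi]\,[X_*(T):\mathbf{Z}\Phi^\vee]$. If $p$ divides $e(G)$, then the vectors $h_\alpha=d\alpha^\vee(1)$ do not span $\ft$. Choose a non-zero $\tau\in\ft^*\subseteq\g^*$ that kills them all. For $u$ in the root subgroup of $\alpha$ and $y\in\g$, the $\ft$-component of ${}^uy-y$ is a multiple of $h_\alpha$. So $\tau$ is $G$-invariant. It kills the root spaces, hence vanishes on $\CN_G$. Thus $\CK$ is supported in $\ker\tau$, and $\supp(\widehat\CK)$ is stable under translation by $\tau$. This support is a non-empty closed cone, so it contains $0$, and hence $\tau$. Therefore $\tau\in\CN^*_G\cap\ft^*$, contrary to Lemma \ref{lem_nilp_levi}.

\medskip
\underline{Step 3}: \emph{the general case.} By Step 1 and Lemma \ref{lem_isolated}, there is a non-zero precuspidal sheaf supported on $\CN_G$. Let $G_{sc}$ be the simply connected cover of $G'$. Let $G_1$ be the quotient of $G_{sc}$ by the identity component of its scheme-theoretic centre, which is an infinitesimal group. Then $G_1$ satisfies the hypothesis of Step 2.

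Let $q$ be either of the maps $G_{sc}\to G$ and $G_{sc}\to G_1$. Its differential identifies the nilradicals of corresponding parabolics, so it is surjective on nilpotent cones. It is injective on nilpotent cones by uniqueness of the Jordan decomposition, since $\ker(dq)$ consists of central semisimple elements. The induced map of nilpotent cones is also proper, because both cones are images of $G_{sc}\times^B\mathrm{Lie}(R_uB)$ under proper maps, where $B$ is a Borel subgroup of $G_{sc}$. So it is a universal homeomorphism. It maps $y+\fu$ isomorphically onto $dq(y)+\fu$ for each nilpotent $y$ in a Levi subalgebra. Hence a sheaf on the nilpotent cone of the target is precuspidal if and only if its pullback is.

We can therefore pull our sheaf back to $\CN_{G_{sc}}$. As $G_{sc}\to G_1$ is a universal homeomorphism, the pullback descends to a non-zero $G_1$-equivariant precuspidal sheaf on $\CN_{G_1}$. Step 2 shows that $p$ does not divide $e(G_1)=e(G)$.

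The centre of $G'$ now has order prime to $p$. So $Z_G\times G'\to G$ is étale, which gives 1). Step 2 applies to $G'$, which gives 3). By Step 1, $\CK$ is supported on $\fz\times\CN_{G'}$, and 2) follows from $(\ast)$.
\end{proof}

\begin{lemma}\label{lem_structure}
In both cases, let $\CK\in IrrPerv_L(X_L)$ be precuspidal. Then
\[\nu^*\CK\cong\textstyle\bigoplus_j\CE_j[\dim Z_L]\BX\CC_j,\]
where the $\CE_j[\dim Z_L]$ are irreducible perverse sheaves on $X_{Z_L}$, and each $\CC_j\in IrrPerv_{L'}(X_{L'})$ is precuspidal and supported on finitely many orbits. If one $\CE_j$ is a character local system, then $\CK$ is cuspidal. If $\CK$ is cuspidal, then every $\CE_j$ is a character local system.
\end{lemma}

\begin{proof}
In the Lie algebra case this is Theorem \ref{thm_cusp}, and there is a single summand. In the group case, $\nu$ is the composite of a universal homeomorphism and a finite étale Galois cover. So $\nu^*\CK$ is perverse and semisimple, and it is precuspidal. The elements $s\in T$ whose centraliser in $L$ has maximal semisimple rank form finitely many cosets of $Z_L$. By Lemma \ref{lem_isolated}, $\nu^*\CK$ is supported on the product of $Z_L$ with finitely many classes. Now apply $(\ast)$.

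By adjunction, $\CK$ is a subobject of $\nu_*(\CE_j[\dim Z_L]\BX\CC_j)$. If $\CE_j$ is a character local system, this pushforward is equivariant against $\CE_j$ under translation by $Z_L$, and so is its subobject $\CK$ \cite[4.2.6]{BBD82}. The last assertion is immediate from the definition.
\end{proof}

\begin{theorem}\label{thm_adm}
In both cases, $\CF\in IrrPerv_G(X)$ is a character sheaf if and only if it is admissible, and cuspidal sheaves have nilpotent singular support.

In the Lie algebra case, let $(P,\CK)$ be a datum for $\CF$, and let $\chi^*:\g^*\to\g^*\git G$ be the quotient map. Then the following are equivalent:\\
a) $\CF$ is a character sheaf;\\
b) $\supp(\widehat\CF)$ lies in a fibre of $\chi^*$;\\
c) $\CK$ is cuspidal;\\
d) $\CF$ is admissible.
\end{theorem}

\begin{proof}
In the group case we quote Lusztig. Every character sheaf is a summand of the induction of a cuspidal sheaf, and the constituents of the induction of a character sheaf are character sheaves \cite[4.4, 4.8, 7.1.6]{Lus85}. Every cuspidal sheaf is a character sheaf by \cite[23.1]{Lus85}, which holds for all $p$ by \cite[3.10]{Lus12}. Character sheaves have nilpotent singular support by \cite[1.1]{Psa25}.

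In the Lie algebra case, cuspidal sheaves have nilpotent singular support by Theorem \ref{thm_cusp}. The implications a) $\Rightarrow$ b) and c) $\Rightarrow$ d) are clear.

d) $\Rightarrow$ b). By Theorem \ref{thm_cusp}, the Fourier transform of a cuspidal sheaf on $\fl$ is supported on $\xi+\CN_L^*$ for some $L$-fixed $\xi\in\fl^*$. Its induction is supported on the saturation of $\xi+\CN^*_L+\fp^\perp$, where $\chi^*$ takes the constant value $\chi^*(\xi)$.

b) $\Rightarrow$ c). Let $\Xi$ be the fibre, and write $\CK=\CE\BX\CC$ as in Theorem \ref{thm_cusp}. Since $\widehat\CK$ is a subobject of $\Res^G_{P^-}\widehat\CF$, it is supported on $\Xi\cap\fl^*$. The support of $\widehat\CC$ contains $0$, so $\supp(\widehat\CE)\subseteq\Xi\cap\ft^*$. The map $\chi^*|_{\ft^*}$ is finite, because it is given by homogeneous polynomials whose only common zero is $0$ (Lemma \ref{lem_nilp_levi}). So $\widehat\CE$ is a skyscraper sheaf, and $\CK$ is cuspidal.

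b) $\Rightarrow$ a). For fixed $\Xi$, the previous paragraph leaves finitely many choices for $P$, $\CE$ and $\CC$. So $\Xi$ supports only finitely many irreducible equivariant perverse sheaves. Each orbit in $\Xi$ provides one, so $\Xi$ is a finite union of orbits. Hence the irreducible set $\supp(\widehat\CF)$ is an orbit closure.
\end{proof}

\section{Sheaves with nilpotent singular support}\label{sec_nilp}
From now on we treat both cases together. The goal of this section is:

\begin{theorem}\label{thm_classify}
$\CF\in IrrPerv_G(X)$ has nilpotent singular support if and only if it is an irreducible constituent of $\Ind^G_P(\delta^*\CE\otimes\CK_0)$ for some $P$, some cuspidal sheaf $\CK_0$ on $X_L$, and some local system $\CE$ on $X_{L/L'}$.
\end{theorem}

The main point is the following lemma.

\begin{lemma}\label{lem_lisse}
Let $\CF\in IrrPerv_G(X)$ have nilpotent singular support, and let $(P,\CK)$ be a datum for it. Then the sheaves $\CE_j$ of Lemma \ref{lem_structure} are irreducible local systems on $X_{Z_L}$. Moreover, $\dim\chi(\supp(\CF))\geq\dim Z_L$.
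\end{lemma}

\begin{proof}
By Proposition \ref{prop_SS}, $\CK$ has nilpotent singular support. The map $\delta$ is smooth. A non-zero covector of $X_{L/L'}$ pulls back to a non-zero element of $\ft^*$, which is not nilpotent by Lemma \ref{lem_nilp_levi}. So $\delta$ is ULA relative to $\CK$.

The maps $\nu$ and $pr_1$ identify $X_{Z_L}\times X_{L'}$ with the fibre product $X_L\times_{X_{L/L'}}X_{Z_L}$. This holds even if $\nu$ is inseparable. By base change, $pr_1$ is ULA relative to $\nu^*\CK$, and hence relative to each $\CE_j\BX\CC_j$. On the open orbit $\CO$ of its support, $\CC_j$ is a shifted local system, and it is trivialised by a finite étale cover $\widetilde\CO$. So the pullback of $\CE_j$ to $X_{Z_L}\times\widetilde\CO$ is ULA over $X_{Z_L}$. This property descends along smooth surjections. Thus the identity map is ULA relative to $\CE_j$, which means that $\CE_j$ is lisse.

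In particular, $\supp(\CK)$ contains a coset $X_{Z_L}y$. As $\chi$ has finite fibres on this coset, the inequality follows from Lemma \ref{lem_datum}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_classify}]
A cuspidal sheaf has nilpotent singular support by Theorem \ref{thm_adm}. This property is preserved by tensoring with a local system, by induction (Proposition \ref{prop_SS}), and by passing to constituents. This proves the ``if'' direction.

Conversely, let $(P,\CK)$ be a datum for $\CF$, and put $r=\dim Z_L$. By Lemma \ref{lem_lisse}, $\CE_1$ is a local system. The map $\beta=\delta|_{X_{Z_L}}$ is an isogeny in the group case, and an isomorphism in the Lie algebra case by Theorem \ref{thm_cusp}. So $\CE=\beta_*\CE_1$ is a local system on $X_{L/L'}$, and $\CE_1$ is a quotient of $\beta^*\CE$. The sheaf $\CK$ is a subobject of $\nu_*(\CE_1[r]\BX\CC_1)$, which is therefore a quotient of
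\[\nu_*(\beta^*\CE[r]\BX\CC_1)\cong\delta^*\CE\otimes\nu_*(\Ql[r]\BX\CC_1).\]
The last factor is perverse, precuspidal, and equivariant under translation by $X_{Z_L}$. So its constituents are cuspidal. Thus $\CK$ is a constituent of $\delta^*\CE\otimes\CK_0$ for some cuspidal $\CK_0$. We conclude by the exactness of $\Ind^G_P$.
\end{proof}

\begin{corollary}\label{cor_cusp}
Let $G$ be semisimple and $\CF\in IrrPerv_G(\g)$. The following are equivalent:\\
1) $\CF$ is cuspidal;\\
2) $\CF$ is supported on $\CN_G$ and $\widehat\CF$ is supported on $\CN^*_G$;\\
3) $\CF$ is orbital and is a character sheaf;\\
4) $\CF$ is supported on $\CN_G$ and has nilpotent singular support.
\end{corollary}

\begin{proof}
By Theorem \ref{thm_cusp}, 1) implies 2) and 4). By Theorem \ref{thm_adm}, 2) implies 3). Suppose that 3) or 4) holds. Then $\chi(\supp(\CF))$ is a point, and $\CF$ has nilpotent singular support (in case 3), by Theorems \ref{thm_adm} and \ref{thm_classify}). For a datum $(P,\CK)$, Lemma \ref{lem_lisse} gives $\dim Z_L=0$. So $P=G$, and $\CF=\CK$ is cuspidal.
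\end{proof}

\section{The microlocal characterisation}\label{sec_main}
We can now state the main theorem for both cases. Its proof follows three preparatory results.

\begin{theorem}\label{thm_main}
Let $p>0$ be arbitrary, let $X$ be $\g$ or $G$, and let $\CF\in IrrPerv_G(X)$. The following are equivalent:\\
1) $\CF$ is a character sheaf;\\
2) $\CF$ is admissible;\\
3) $\CF$ has nilpotent singular support and is quasi-admissible;\\
4) $\CF$ has nilpotent singular support and is moderate.
\end{theorem}

We first compute an induced sheaf in the central directions. Call a map $\phi:xC_x\to X_{Z_L}$ \underline{standard} if it has the form $xc\mapsto z_0\cdot{}^gc$, where $z_0\in X_{Z_L}$ and $g\in G$ satisfies ${}^gC_x\subseteq X_{Z_L}$.

\begin{lemma}\label{lem_ind}
Let $\CK\in IrrPerv_L(X_L)$ be precuspidal, with $\CE_j$ as in Lemma \ref{lem_structure}. For every $x\in X$, the sheaf $(\Ind^G_P\CK)|_{A_x}$ is a finite direct sum of shifts of sheaves $(\phi^*\CE_j)|_{A_x}$ with $\phi$ standard.
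\end{lemma}

\begin{proof}
We may assume that $s=x_s$ lies in $X_T$. Put $H=H_x$, and let $xc\in A_x$. The fibre of $a$ over $xc$ consists of the cosets $gP$ such that $X_{{}^gP}$ contains both $sc$ and $x_n$. It contains $sc$ if and only if ${}^gP$ contains a maximal torus of $H$. The cosets with this property form finitely many disjoint closed orbits $HwP/P$, with $w\in N_G(T)$. Hence the fibre does not depend on $c$. As a reduced variety,
\[a^{-1}(A_x)=\textstyle\bigsqcup_wA_x\times Y_w,\qquad Y_w=\{gP\in HwP/P\mid x_n\in X_{{}^gP}\}.\]
By proper base change, $(\Ind^G_P\CK)|_{A_x}$ is the direct sum of the contributions of these pieces. After conjugating $x$ by $w^{-1}$, it suffices to treat $w=1$.

The variety $\widetilde Y=\{h\in H\mid{}^{h^{-1}}x_n\in X_P\}$ is an $(H\cap P)$-torsor over $Y_1$. The pullback of $\widetilde\CK$ to $A_x\times\widetilde Y$ is the pullback of $\CK$ by
\[(xc,h)\mapsto sc\cdot n(h),\qquad n(h)=\pi({}^{h^{-1}}x_n)\in\CN_{H\cap L}.\]
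Assume that this pullback is non-zero. The connected centraliser of $sc$ in $L$ is $H\cap L$. In the group case, $H\cap L$ has the same semisimple rank as $L$, by Lemma \ref{lem_isolated}. In the Lie algebra case, $H\cap L=L$, and the $L$-fixed vectors in $\fl$ form $\mathrm{Lie}(Z_L)$, by Theorem \ref{thm_cusp}. In either case $C_x\subseteq X_{Z_L}$.

Write $s=z_0s'$ with $z_0\in X_{Z_L}$ and $s'\in X_{T\cap L'}$. Then $sc\cdot n(h)=\nu(z_0c,\,s'n(h))$. Put $\phi(xc)=z_0c$. The decomposition in Lemma \ref{lem_structure} is $L$-equivariant, since its terms are perverse and $L$ is connected. So the restriction of $\widetilde\CK$ to $A_x\times Y_1$ has the form $\bigoplus_j\phi^*\CE_j\BX\CC_j'$ for some sheaves $\CC'_j$ on $Y_1$. The Künneth formula finishes the proof.
\end{proof}

Next we show that the local systems $\CE_j$ are visible at a general point of the support.

\begin{proposition}\label{prop_generic}
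Let $\CF\in IrrPerv_G(X)$ have nilpotent singular support, and let $(P,\CK)$ be a datum for it. Let $S^\circ$ be a $G$-stable dense open subset of $S=\supp(\CF)$. There exist $x\in X$ and a dense open subset $A\subseteq A_x$, contained in $S^\circ$, such that:\\
1) ${}^GA$ is dense in $S$;\\
2) $\CF|_A[-\dim S]$ is a non-zero direct sum of local systems $(\phi^*\CE_j)|_A$, where each $\phi:xC_x\to X_{Z_L}$ is a standard isomorphism.
\end{proposition}

\begin{proof}
Put $d=\dim S$. The kernel $\CM$ of $\Ind^G_P\CK\to\CF$ is perverse, so the support of $\CH^{1-d}(\CM)$ has dimension less than $d$. After shrinking $S^\circ$, we may assume that $\CF|_{S^\circ}=\CL[d]$ for a non-zero local system $\CL$, and that
\begin{equation}\label{eq_surj}
\CH^{-d}(\Ind^G_P\CK)|_{S^\circ}\to\CL
\end{equation}
is surjective. Finitely many sets ${}^GA_x$ cover $X$. So we can choose $x$ such that the saturation of $A=A_x\cap S^\circ$ is dense in $S$.

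By \eqref{eq_surj}, $\Ind^G_P\CK$ is non-zero on $A_x$. By Lemma \ref{lem_ind}, a standard map exists, so $\dim A_x\leq\dim Z_L$. On the other hand, $\chi(A)$ is dense in $\chi(S)$. Lemma \ref{lem_lisse} then gives
\[\dim Z_L\leq\dim\chi(S)\leq\dim A\leq\dim A_x\leq\dim Z_L .\]
Hence the locally closed subset $A$ is dense and open in $A_x$, and every standard map is an isomorphism. By Lemmas \ref{lem_ind} and \ref{lem_lisse}, the source of \eqref{eq_surj} restricts on $A$ to a direct sum of irreducible local systems $(\phi^*\CE_j)|_A$. The same is therefore true of its quotient $\CL|_A$.
\end{proof}

The last ingredient is an analogue of Liouville's theorem.

\begin{lemma}\label{lem_liouville}
Let $V$ be a vector space or a torus, and let $\CE$ be an irreducible local system on $V$. If $\CE$ is moderate at every point of a dense open subset $V^\circ$, then $\CE$ is a character local system.
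\end{lemma}

\begin{proof}
\underline{The affine line}. For every $b\in k$, the sheaf $\CE_b=\CE\otimes\CL_\psi(bt)$ has slopes $\leq1$ at $\infty$. By the Grothendieck--Ogg--Shafarevich formula, its Euler characteristic is $\geq0$. If no $\CE_b$ is constant, then $H^0_c(\AAA^1,\CE_b)$ and $H^2_c(\AAA^1,\CE_b)$ vanish for all $b$, and hence so does $H^1_c(\AAA^1,\CE_b)$. This gives $\widehat\CE=0$, which is absurd. So some $\CE_b$ is constant.

\medskip
\underline{Vector spaces}. Let $\sigma:\pi_1(V)\to\mathbf{GL}_r(R)$ be the monodromy representation, where $R$ is the ring of integers of a finite extension of $\mathbf{Q}_\ell$. By Bertini's theorem \cite[6.3, 6.7]{Jou83}, a connected finite étale cover of $V$ stays connected over a general line. So for each $N$ there is a line meeting $V^\circ$ whose fundamental group has the same image as $\pi_1(V)$ in $\mathbf{GL}_r(R/\ell^N)$.

The image of $\sigma$ contains a basis of the matrix algebra, and a small perturbation of a basis is a basis. Hence, for $N$ large, $\CE$ is irreducible on such a line. The previous case gives $r=1$ and $\sigma^p\equiv1$ modulo $\ell^N$. As $N$ is arbitrary, $\sigma^p=1$. So $\CE\cong\CL_\psi(f)$ for a polynomial $f$, and we may assume that no monomial of $f$ is a $p$-th power.

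Suppose that $f$ has degree $D\geq2$, and let $f_n$ denote its homogeneous part of degree $n$. Then $df_D\neq0$. If $p\nmid D$, the slope along a general line is $D$, contrary to the hypothesis. Suppose $p\mid D$. The coefficient of $t^{D-1}$ in $f(x+tc)$ is $(df_D)_c(x)+f_{D-1}(c)$, which is non-zero for general $(x,c)$. The term of degree $D$ is Artin--Schreier equivalent to a term of degree $D/p$. Unless $p=D=2$, the slope is therefore $D-1\geq2$, again a contradiction. If $p=D=2$, the coefficient of $t^3$ in $f(x+tc+t^2c')$ is $(df_2)_c(c')$. It is non-zero for suitable $c,c'$, and the slope is then $3>2$. We conclude that $f$ is linear.

\medskip
\underline{Tori}. We use induction on $\dim V$. Write $V=V'\times\Gm$, with projection $q$ to $V'$. On a general closed fibre of $q$, the sheaf $\CE$ is tame at $0$ and $\infty$, so its Euler characteristic is zero. As $q_!\CE$ is constructible, the Euler characteristic also vanishes on the geometric generic fibre. By the Grothendieck--Ogg--Shafarevich formula, $\CE$ is tame on that fibre. So it has a rank one quotient there, which comes from a tame local system $\CL$ on $\Gm$ over $k$.

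Put $\CE_0=\CE\otimes pr_2^*\CL^{-1}$. Over a dense open subset of $V'$, the sheaf $\CH^2(q_!\CE_0)$ is a non-zero local system. The canonical map $\CE_0\to q^*\CH^2(q_!\CE_0)$ is surjective there, since on each fibre it is the map to the coinvariants. By irreducibility it is an isomorphism. Hence $\CE\cong\CE'\BX\CL$ on a dense open subset of $V$, where $\CE'=\CE|_{V'\times\{1\}}$. As $V$ is normal, this holds on all of $V$. By quasi-unipotence, $\CL$ has finite order. Finally, $\CE'$ satisfies the hypothesis of the lemma, so we conclude by induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
The equivalence of 1) and 2) is Theorem \ref{thm_adm}. The implication 3) $\Rightarrow$ 4) was noted after Definition \ref{def_mod}.

2) $\Rightarrow$ 3). Let $\CF$ be a constituent of $\Ind^G_P\CK$ with $\CK$ cuspidal. It has nilpotent singular support by Theorem \ref{thm_classify}. By Lemma \ref{lem_structure}, the $\CE_j$ are character local systems, and $\CK$ is the middle extension of a local system with finite monodromy. The Decomposition Theorem \cite{BBD82} shows that $\CF$ is a direct summand of $\Ind^G_P\CK$. Pullback by a standard map preserves character local systems. So $\CF$ is quasi-admissible by Lemma \ref{lem_ind}.

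4) $\Rightarrow$ 2). Let $(P,\CK)$ be a datum for $\CF$. The condition in Definition \ref{def_mod} is invariant under conjugation, so it holds on a $G$-stable dense open subset $S^\circ$ of the support. Take $x$ and $A$ as in Proposition \ref{prop_generic}, and let $(\phi^*\CE_j)|_A$ be a summand of $\CF|_A[-\dim S]$.

For $y\in A$, we have $yC_y=xC_x$. Each curve through $y$ in Definition \ref{def_mod} lies in $A$ for all but finitely many $t$. Hence $\phi^*\CE_j$ is moderate at every point of $A$. As $\phi$ is a translate of an isomorphism of groups, and is linear up to translation in the Lie algebra case, $\CE_j$ is moderate at every point of $\phi(A)$. By Lemma \ref{lem_liouville}, $\CE_j$ is a character local system. By Lemma \ref{lem_structure}, $\CK$ is cuspidal. So its induction has the admissible sheaf $\CF$ as a quotient.
\end{proof}

\begin{corollary}\label{cor_tame}
Let $\CF\in IrrPerv_G(G)$ be the middle extension of a local system which has finite monodromy and is tame on every smooth curve mapping to its domain. Then $\CF$ is a character sheaf if and only if it has nilpotent singular support.
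\end{corollary}

\begin{proof}
Let $S^\circ$ be the domain of the local system, and let $x\in S^\circ$. A curve $t\mapsto x\lambda(t)$ either lies generically in $S^\circ$, or meets $\supp(\CF)$ for only finitely many $t$. So $\CF$ is moderate, and Theorem \ref{thm_main} applies.
\end{proof}

\begin{remark}\label{rmk_sharp}
1) For every $G\neq1$, nilpotent singular support alone is not enough. Let $f$ be a non-constant homogeneous invariant polynomial on $\g$, and let $m>1$ be prime to $p$. The sheaf $\CL_\psi(f^m)[\dim G]$ is equivariant, and its singular support is the zero section. Choose $z\in\ft$ with $f(z)\neq0$. Along $k^\times z\subseteq A_z$, the slope at infinity is at least $m$. So the sheaf is not quasi-admissible, and hence is not a character sheaf. On the group, take $\CL_\psi(bf)[\dim G]$, with $f$ a non-constant class function and $b\in k$ general. It is wildly ramified along a suitable curve $x\lambda(t)$ in $T$, with $x$ regular.

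2) The parabolas in Definition \ref{def_mod} are needed when $p=2$. For $G=\Gm^2$, the local system $\CL_\psi(uv)$ on $\g=\AAA^2$ has slopes $\leq1$ on every line, but does not give a character sheaf.
\end{remark}

\begin{remark}
In the Lie algebra case, Theorems \ref{thm_cusp}, \ref{thm_adm} and \ref{thm_classify}, and the equivalence of 1), 2) and 4) in Theorem \ref{thm_main}, also hold with $\Fl$-coefficients. The only step that requires coefficients of characteristic zero is the use of the Decomposition Theorem in 2) $\Rightarrow$ 3), and it can be bypassed. If $\CF$ is a character sheaf with datum $(P,\CK)$, then $\CK$ is cuspidal by Theorem \ref{thm_adm}. So $\CF$ has nilpotent singular support by Theorem \ref{thm_classify}, and is moderate by Proposition \ref{prop_generic}.
\end{remark}

\end{document}
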